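\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DIV}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\allowdisplaybreaks

\begin{document}
\title{On the motion of a random cloud of small rigid balls in an incompressible viscous fluid: the effective stress to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider neutrally buoyant rigid balls of radius $\eps$ which start from random positions and move freely in a three dimensional Navier--Stokes fluid. Their volume fraction is $\phi=\eps^\alpha$. For every $M$ and every sufficiently small $\alpha>0$ we prove that, with probability tending to one, the fluid and all the balls follow a deterministic flow up to an error $O(\phi^{M+1})$. This flow solves the equations of a fluid with memory. The coefficient of $\phi^m$ in its stress is determined by the motion of $m$ spheres in a linear flow. The first two coefficients are those of Einstein and of Batchelor and Green.
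\end{abstract}

\section{Introduction}

We consider $N$ rigid balls $B_i(t)=B(X_i(t),\eps)$ in an incompressible viscous fluid which occupies the rest $\mathcal F(t)$ of $\R^3$. The balls have the same density as the fluid, and we normalise this density and the viscosity to one. The velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{fluid}
\begin{aligned}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\quad \DIV u&=0 &&\text{in }\mathcal F(t),\\
u&=X_i'+\Omega_i\times(x-X_i) &&\text{on }\partial B_i(t),
\end{aligned}
\end{equation}
and $u$ vanishes at infinity. Let $Du$ be the symmetric gradient, $\sigma=2Du-p\,\mathrm{Id}$, and let $n$ be the normal pointing into the fluid. Newton's laws read
\begin{equation}\label{body}
\tfrac{4\pi}{3}\eps^3X_i''=\oint_{\partial B_i}\sigma n,\qquad
\tfrac{8\pi}{15}\eps^5\Omega_i'=\oint_{\partial B_i}(x-X_i)\times\sigma n .
\end{equation}

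A single shrinking body does not affect the limit flow \cite{LT,HI}, and Bravin and Ne\v{c}asov\'a \cite{BN} proved that a light one is transported by it. Feireisl, Roy and Zarnescu \cite{FRZ} showed that a cloud of order $|\log\eps|$ bodies is still negligible. For arbitrary initial positions, \cite{BFRZ} reaches $N\ll\eps^{-3/5}$ for the fluid and $N\ll\eps^{-2/5}$ for the trajectories, up to logarithms. None of these results describes the effect of the balls on the fluid.

This effect is expected to be governed by the volume fraction $\phi\approx N\eps^3$. Einstein \cite{Ein} found the viscosity $1+\frac52\phi$. Batchelor and Green \cite{BG} computed the term of order $\phi^2$, which involves the relative motion of pairs of spheres. For the steady Stokes equations around \emph{given} particles these formulas are now theorems \cite{NS,GVH,GV}, and Duerinckx and Gloria \cite{DG} obtained the expansion to all orders. For \emph{moving} particles, H\"ofer and Schubert \cite{HoS} and Duerinckx \cite{Du} derived the first order correction to the viscosity. They neglect inertia and assume that all distances are at least of order $N^{-1/3}$ and that $\phi\log N$ is small. Beyond first order the stress depends on the microscopic arrangement of the particles, which is itself produced by the flow. The coupling of the two is stated as an open problem in \cite{DG2,Du}, in \cite{DG2} even in the semi-dilute regime.

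We solve this problem to every order for the full system \eqref{fluid}--\eqref{body}, with random initial positions and $N\approx\eps^{-3+\alpha}$, where $\alpha>0$ is small. The initial configuration contains many groups of balls at distance of order $\eps$ from each other, and their interaction is not modified in any way. We show that the suspension behaves like a fluid whose extra stress at a material point with volume fraction $s$ is
\[
s\,\cT_1[A]+s^2\,\cT_2[A]+\dots+s^M\,\cT_M[A]+O(\phi^{M+1}),
\]
where $A$ is the history of the velocity gradient at that point.

The proof has three parts. A parabolic version of the method of reflections gives a Lipschitz bound for $u$ at all scales larger than $\eps$. Next we split the Stokes kernel into a smooth part and a part of finite range, in the manner of Ewald summation \cite{Has}. After a short average in time, the balls solve a system of ordinary differential equations of finite range, driven by the mollified velocity. Finally we prove that the stress of this system concentrates around its mean and that the mean has an expansion in $\phi$. The use of sensitivity estimates to prove concentration comes from quantitative stochastic homogenization \cite{GO}. The formula for $\cT_m$ is a dynamic version of the cluster formula of \cite{DG}. The absence of collisions between finitely many spheres in Stokes flow is due to Hillairet and Sabbagh \cite{HS}; the quantitative variant that we need is proved in Appendix \ref{app:A}.

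\section{Definition of weak solutions and main result}

We extend $u$ to each ball by its rigid velocity, and write $B=B(0,1)$.

\begin{Definition}
A pair $(u,(X_i))$ is a weak solution of \eqref{fluid}--\eqref{body} on $[0,T]$ with initial velocity $u^{in}_\eps$ if
\begin{itemize}
\item $u\in C_w([0,T];L^2)\cap L^2(0,T;H^1)$ is solenoidal, the balls do not overlap, $Du=0$ in $B_i(t)$, and $X_i$ is Lipschitz with $X_i'=\fint_{B_i(t)}u$;
\item for all solenoidal $\psi\in C_c^\infty([0,T)\times\R^3)$ with $D\psi=0$ near the balls,
\[
\int_0^T\!\!\int u\cdot(\partial_t\psi+u\cdot\nabla\psi)-\nabla u:\nabla\psi=-\int u^{in}_\eps\cdot\psi(0);
\]
\item $\|u(t)\|_{L^2}^2+2\int_0^t\|\nabla u\|_{L^2}^2\le\|u_\eps^{in}\|_{L^2}^2$ for all $t$.
\end{itemize}
\end{Definition}
For the existence theory see \cite{Fei,FRZ}. Our result applies to every weak solution.

\medskip\noindent\textbf{The initial data.}
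Fix $b>2$, a function $\rho\in C_c^\infty(\R^3)$ with $0\le\rho\le1$, and a solution $u_0\in\bigcap_sC([0,T];H^s)$ of the Navier--Stokes equations in $\R^3$. No smallness is assumed on $u_0$ or $T$. For a finite set $S$, let $S^\flat$ be obtained by deleting every point which has another point within distance $b$. Let $\cP$ be a Poisson process of intensity $\phi\rho(\eps x)/|B|$. The initial centres are
\[
X_i(0)=\eps x_i,\qquad x_i\in\cP^\flat .
\]
The initial velocity is any solenoidal field, rigid on the balls, such that
\begin{equation}\label{init}
\operatorname{supp}\big(u_\eps^{in}-u_0(0)\big)\subset\bigcup_iB(X_i(0),b\eps/2),\qquad\|\nabla u^{in}_\eps\|_{L^\infty}\le C .
\end{equation}
Such fields are obtained by cutting off a vector potential near each ball.

\medskip\noindent\textbf{The constitutive law.}
Let $G$ be the fundamental solution of the steady Stokes system. Fix a radial $\eta\in C_c^\infty(B)$ with $\int\eta=1$ and $\int|x|^2\eta=0$, and set
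\[
\eta_L=L^{-3}\eta(\cdot/L),\qquad G_L=G-\eta_L*G .
\]
Since $G$ is biharmonic away from the origin, $G_L$ is supported in $\overline{B(0,L)}$. Moreover $|\nabla^qG_L|\le C_q|x|^{-1-q}$.

Let $\cD\subset L^2(B)$ be the space of restrictions $D\psi|_B$ of solenoidal fields $\psi\in H^1(\R^3)$. Korn's inequality and the Bogovski\u{\i} operator \cite{Ga} show that for every $c>0$ one can choose $\psi$ with
\begin{equation}\label{ext}
\operatorname{supp}\psi\subset B(0,1+c/2),\qquad\|\psi\|_{H^1}\le C_c\|D\psi\|_{L^2(B)} .
\end{equation}
In particular $\cD$ is closed. For $\Sigma\in\cD$, extended by zero, put $v_\Sigma=G_L*\DIV\Sigma$ and
\[
\cG(r)\Sigma=Dv_\Sigma(r+\cdot)|_B,\qquad\cV(r)\Sigma=\fint_Bv_\Sigma(r+y)\,dy .
\]
Given a continuous trace-free matrix $A(t)$, $0\le t\le T$, consider the system
\begin{equation}\label{model}
\sum_j\cG(Y_i-Y_j)\Sigma_j=-A^{sym},\qquad Y_i'=AY_i+\sum_j\cV(Y_i-Y_j)\Sigma_j,\qquad Y_i(0)=x_i .
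\end{equation}
With $G$ in place of $G_L$, this is exactly the motion of force-free and torque-free unit spheres in the Stokes flow $A(t)x$, and $\int_B\Sigma_i$ is the stresslet of the sphere $i$.

For a finite set $S$, run \eqref{model} from $(S\cup\{0\})^\flat$. Let $F(S)$ be the value of $\fint_B\Sigma_i(t)$ for the sphere which starts at the origin, and $F(S)=0$ if that point is deleted. For $m\ge0$ define
\begin{equation}\label{Tm}
\cT^L_{m+1}[A](t)=\frac1{m!\,|B|^m}\int_{(\R^3)^m}\sum_{S\subset\{y_1,\dots,y_m\}}(-1)^{m-\#S}F(S)\,dy_1\dots dy_m .
\end{equation}

\begin{Theorem}\label{th:law}
Let $m\ge1$ and $a>0$. For $L$ large, $\cT_m^L[A]$ is well defined for $\|A\|_\infty\le a$, and it converges to a limit $\cT_m[A]$ with $\|\cT_m^L[A]-\cT_m[A]\|_\infty\le C_{m,a}L^{-1/10}$. The map $\cT_m$ is smooth for the uniform norm, with derivatives bounded on bounded sets. The value $\cT_m[A](t)$ depends only on $A|_{[0,t]}$, and $\cT_1[A]=5A^{sym}$.
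\end{Theorem}

The effective system of order $M$ is
\begin{equation}\label{eff}
\begin{gathered}
\partial_tU+U\cdot\nabla U-\Delta U+\nabla P=\DIV\TT,\qquad\DIV U=0,\qquad U(0)=u_0(0),\\
\TT(t,\Phi_t(y))=\sum_{m=1}^M(\phi\rho(y))^m\,\cT_m\big[s\mapsto\nabla U(s,\Phi_s(y))\big](t),
\end{gathered}
\end{equation}
where $\Phi_t$ is the flow of $U$. We measure errors in the norms
\[
\|f\|_{(p)}=\sup_{x\in\R^3}\Big(\fint_{B(x,\eps)}|f|^p\Big)^{1/p}.
\]

\begin{Theorem}\label{th:main}
Let $M\ge1$, $0<\alpha\le\frac1{100(M+1)}$ and $\phi=\eps^\alpha$. There are constants $c,C>0$ such that the following holds for small $\eps$. System \eqref{eff} has a unique solution with $\|U-u_0\|_{L^\infty(0,T;C^{2,1/2})}\le C\phi$. On an event whose probability tends to one as $\eps\to0$, every weak solution of \eqref{fluid}--\eqref{body} with the above data belongs to $L^\infty(0,T;H^1)\cap H^1(0,T;L^2)$, the gaps between the balls stay larger than $c\eps$, and
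\[
\|u(t)-U(t)\|_{(2)}+|X_i'(t)-U(t,X_i(t))|+|X_i(t)-\Phi_t(X_i(0))|\le C\phi^{M+1}
\]
for all $i$ and all $t\in[0,T]$.
\end{Theorem}

For $M=1$ the viscosity in \eqref{eff} is Einstein's $1+\frac52\phi\,\rho\circ\Phi_t^{-1}$. The next term is
\[
\cT_2[A]=-5b^3A^{sym}+\lim_{L\to\infty}\frac3{4\pi}\int_{|y|>b}\big(F(\{y\})-F(\emptyset)\big)\,dy .
\]
The first summand accounts for the deleted points. The second is the integral of Batchelor and Green over the trajectories of pairs, with the cut-off in the role of their renormalisation. We do not treat a volume fraction independent of $\eps$, and we do not claim that the series $\sum s^m\cT_m$ converges.

\section{Proof of the main result}

We state three lemmas on the system \eqref{model} and one on the Navier--Stokes system, and deduce the two theorems from them. The lemmas are proved in Sections \ref{sec:model} and \ref{sec:NS}.

\subsection{The system of finite range}

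Fix $a>0$, $\beta\ge1$ and an integer $k$, assume $\|A\|_\infty\le a$, and put
\[
L=\phi^{-\beta},\qquad\ell=|\log\phi|,\qquad R=\phi^{-1/6},\qquad d=\phi^{-1/3},\qquad\theta=\phi^{1/3}.
\]
Constants may depend on all fixed parameters but not on $\phi$, which is always small. Everything below remains true if $G_L$ is replaced by $G_{L_1}$ with $L\le L_1\le2L$.

Join two points of a finite set if their distance is at most $R$. We call the connected components \emph{clusters} and write $i\sim j$ for two points of the same cluster. The set is \emph{admissible} if each cluster has at most $k$ points and each ball of radius $d$ contains at most $\ell$ points. The operation $\flat$ acts inside each cluster. When we pass to a subset we keep the partition into clusters.

Consider a Poisson process of intensity at most $\phi$ in a ball of radius $\phi^{-K}$. The expected number of connected subsets with $k+1$ points is at most $C\phi^{-3K}(\phi R^3)^k$. A given ball of radius $3d$ contains more than $\ell$ points with probability at most $C^\ell/\lfloor\ell\rfloor!$. Hence, for any $K$ and for $k$ large enough,
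\begin{equation}\label{prob}
\operatorname{Prob}(\text{the process is not admissible})\le\phi^K .
\end{equation}

Write $x_{ij}=|x_i-x_j|$ and $\kappa_{ij}=(1+x_{ij})^{-3}1_{\{x_{ij}\le CL\}}$. Counting in dyadic shells gives, for an admissible set and any fixed $K$,
\begin{equation}\label{sum}
\sum_{j\not\sim i,\ x_{ij}\le\phi^{-K}}x_{ij}^{-3}\le C\ell(R^{-3}+\phi\ell)\le\theta .
\end{equation}
A family $(Y_i)$ is \emph{$c$-regular} if for $i\ne j$
\[
|Y_i-Y_j|\ge2+c,\qquad c\,x_{ij}\le|Y_i-Y_j|\le x_{ij}/c .
\]

\begin{Lemma}\label{l:exist}
There is $c_*\in(0,\frac14e^{-aT-1})$ such that, for every admissible $S$, system \eqref{model} has a unique solution on $[0,T]$ starting from $S^\flat$. It is $2c_*$-regular and $\|\Sigma_i\|\le C$. Moreover $Y_i(t)=\Psi_t(x_i)$, where $\Psi_t$ preserves volume and is bi-Lipschitz with constant $C$.
\end{Lemma}

For any family $(Y_i(t),\Sigma_i(t))$ we define the residuals
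\[
e_i=\sum_j\cG(Y_i-Y_j)\Sigma_j+A^{sym},\qquad f_i=Y_i'-AY_i-\sum_j\cV(Y_i-Y_j)\Sigma_j .
\]
We say that they are bounded by $r_i$ if $\|e_i\|\le r_i$ and $|f_i-f_j|\le x_{ij}(r_i+r_j)$.

\begin{Lemma}\label{l:stab}
Consider two $c$-regular families with bounded stresses which start from the same subset of an admissible set, and denote their difference by $(\delta Y,\delta\Sigma)$. Let $\omega_i>0$ satisfy
\begin{equation}\label{weight}
\omega_j\le C\omega_i\quad\text{for }j\sim i,\qquad\sum_{j\not\sim i}\kappa_{ij}\omega_j\le C\theta\omega_i .
\end{equation}
If the residuals of both families are bounded by $r(t)\omega_i$, then
\[
|\delta Y_i-\delta Y_j|(t)\le Cx_{ij}(\omega_i+\omega_j)\int_0^tr,\qquad\|\delta\Sigma_i(t)\|\le C\omega_i\Big(r(t)+\int_0^tr\Big).
\]
Discarding a set $J$ of indices from such a family changes its residuals by at most $C\sum_{j\in J}\kappa_{ij}$.
\end{Lemma}

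Suppose that the residuals are bounded by $C$, and by $e(t)$ when the initial points lie in $B(0,L^2/4)$. Put $\zeta=e^{-L/8}+\int e\,dt$ and apply the lemma with $\omega_i=\zeta+\exp((|x_i|-L^2/4)/L)$ and $r=C+e/\zeta$. We get, for $x_i,x_j\in B(0,L^2/8)$,
\begin{equation}\label{local}
|\delta Y_i-\delta Y_j|\le C\zeta x_{ij},\qquad\|\delta\Sigma_i(t)\|\le C(\zeta+e(t)).
\end{equation}

From now on $Q$ denotes a cube of side $\sqrt L$.

\begin{Lemma}\label{l:mean}
Fix $M$ and $p<\infty$ and let $k$ be large enough. Let $S$ be a Poisson process in $B(0,L^2)$ with intensity $s(x)/|B|$, where $0\le s(x)\le\phi$ and $|s(x)-s|\le\delta$ for a constant $s\in[0,\phi]$. For $Q\subset B(0,L^2/2)$ put
\[
Z_Q(t)=\frac1{|Q|}\sum_{x_i\in Q\cap S^\flat}\int_B\Sigma_i(t)
\]
if $S$ is admissible, and $Z_Q=0$ otherwise. Then, for every $t$,
\[
\big(\E|Z_Q-\E Z_Q|^p\big)^{1/p}\le CL^{-1/4},\qquad\Big|\E Z_Q-\sum_{m=1}^Ms^m\cT^L_m\Big|\le C(\phi^{M+1/2}+\delta L^6).
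\]
Moreover, for all $m,q$ and $\gamma>0$, the derivatives of order $q$ of $\cT_m^L$ in unit directions are $O(L^\gamma)$.
\end{Lemma}

To pass from cubes to convolutions, let $\Psi$ be bi-Lipschitz with $|Y_i-\Psi(x_i)|\le1$. Let $\chi$ be supported in a ball of radius $2L$, with $|\chi|+L|\nabla\chi|\le CL^{-3}$. For a partition of $\R^3$ into cubes $Q$,
\begin{equation}\label{coarse}
\sum_i\int_B\chi(Y_i+y)\Sigma_i(y)\,dy=\sum_Q\Big(\int_Q\chi\circ\Psi\Big)\frac1{|Q|}\sum_{x_i\in Q}\int_B\Sigma_i+O(L^{-1/2})
\end{equation}
when the stresses are bounded. Indeed $O(L^3)$ balls contribute, each with an error $CL^{-7/2}\|\Sigma_i\|$.

\subsection{The estimate for the Navier--Stokes system}

Let $\mathbb P$ be the Leray projector and
\[
\cK F(t)=\int_0^te^{(t-s)\Delta}\mathbb P\DIV F(s)\,ds .
\]
The kernel $\Gamma$ of $e^{t\Delta}\mathbb P$ satisfies $|\nabla^q\Gamma|\le C_q(|x|+\sqrt t)^{-3-q}$, see \cite{LR}. For functions extended by zero outside the time interval under consideration, put
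\[
\|f\|_*=\sup_{t,x}\Big(\fint_{t-\eps^2}^t\fint_{B(x,\eps)}|f|^2\Big)^{1/2}.
\]

\begin{Lemma}\label{l:NS}
In the setting of Theorem \ref{th:main}, suppose that $\cP$ is admissible and that $(X_i/\eps)$ is $c_*$-regular on $[0,t_1]$. Then $u\in L^\infty(0,t_1;H^1)\cap H^1(0,t_1;L^2)$. There are $\Sigma_i(t)\in\cD$ such that $\Sigma(t,x)=\sum_i\Sigma_i(t,(x-X_i)/\eps)$ satisfies
\begin{equation}\label{whole}
\partial_tu-\Delta u=\mathbb P\DIV(\Sigma-u\otimes u)\qquad\text{in }(0,t_1)\times\R^3,
\end{equation}
and, with $C$ independent of $\eps$ and $t_1$,
\begin{equation}\label{lip}
\sup_t\big(\|u\|_{(5)}+\|\nabla u\|_{(2)}\big)+\|\Sigma\|_*+\eps\|\partial_tu\|_*+\|u\cdot\nabla u\|_*\le C .
\end{equation}
\end{Lemma}

\subsection{Proof of Theorem \ref{th:law}}

Sets with at most $m$ points are admissible when $k\ge m$, so Lemma \ref{l:exist} defines the integrand of $\cT_m^L$ for large $L$. Groups of spheres which start more than $CL$ apart never interact, so this integrand has bounded support. Causality is clear. For one sphere, the classical solution of the Stokes problem gives $\Sigma=5A^{sym}+O(L^{-3})$.

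Fix $m$. Take $M=2m$ and choose $\beta$ so that $\phi^{M+1/2}=L^{-1/5}$. Let $S$ be as in Lemma \ref{l:mean} with constant $s\le\phi$. When $S$ is admissible, let $(Y,\Sigma)$ be the solution with cut-off $L_1\in[L,2L]$. Its residuals in the system with cut-off $L$ come from the smooth field
\[
w=(G_{L_1}-G_L)*\DIV\sum_i\Sigma_i(\cdot-Y_i).
\]
The components of $\nabla w$ are sums of the form \eqref{coarse} with $\int\chi=0$. Since $\Psi_t$ preserves volume, also $\int\chi\circ\Psi_t=0$. Hence $|\nabla w|\le C$ everywhere, and on $\Psi_t(B(0,L^2/3))$
\[
|\nabla w|\le e(t):=CL^{-1/2}+C\max_{Q\subset B(0,L^2/2)}\Big|Z_Q(t)-\sum_{j\le M}s^j\cT_j^{L_1}(t)\Big| .
\]
Lemma \ref{l:mean} with $p$ large gives $\E e(t)\le CL^{-1/5}$. By \eqref{local}, the averages $Z_Q$ of the two solutions over the central cube differ by at most $C(\zeta+e(t))$. We take expectations and use Lemma \ref{l:mean} again:
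\[
\Big|\sum_{j\le M}s^j\big(\cT_j^L-\cT_j^{L_1}\big)\Big|\le C\phi^{M+1/2}\qquad\text{for all }s\in[0,\phi].
\]
All norms on polynomials of degree $M$ are equivalent, so
\[
|\cT_m^L-\cT_m^{L_1}|\le C\phi^{M+1/2-m}\le CL^{-1/10}.
\]
Summing over dyadic values of $L$ proves the convergence.

Finally, restrict $g=\cT_m^L-\cT_m^{L_1}$ to a unit segment in the space of histories $A$. The inequality $\|g\|_{C^q}\le C\|g\|_{C^0}^{1/2}\|g\|_{C^{2q}}^{1/2}$ and the last assertion of Lemma \ref{l:mean} give $\|g\|_{C^q}\le CL^{-1/30}$. By polarisation, all derivatives of $\cT_m^L$ converge uniformly on bounded sets. \qed

\subsection{Proof of Theorem \ref{th:main}}

\emph{Step 1. The effective system.}
Let $\mathcal X^j$ be the space of continuous functions in $L^\infty(0,T;C^{j,1/2})$. The Schauder estimate says that $\cK$ maps $\mathcal X^j$ to $\mathcal X^{j+1}$. With $U=u_0+V$, system \eqref{eff} becomes
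\[
V+\cK(u_0\otimes V+V\otimes u_0)=\cK\big(\TT[u_0+V]-V\otimes V\big).
\]
The operator on the left is invertible on $\mathcal X^1$ and $\mathcal X^2$ by Gr\"onwall's lemma. For solenoidal $U,\tilde U$ in the unit ball of $\mathcal X^2$ around $u_0$, Theorem \ref{th:law} and the chain rule give
\[
\|\TT[U]\|_{\mathcal X^1}\le C\phi,\qquad\|\TT[U]-\TT[\tilde U]\|_{\mathcal X^0}\le C\phi\|U-\tilde U\|_{\mathcal X^1}.
\]
We thus have a contraction, for the norm of $\mathcal X^1$, on a ball of radius $C\phi$ in $\mathcal X^2$.

\medskip\noindent\emph{Step 2. The good event.}
Take $a=\|\nabla u_0\|_\infty+1$ and
\[
L=\phi^{-10(M+1)}\le\eps^{-1/10},\qquad\lambda=\eps L,\qquad\tau=\eps^{3/2},\qquad\iota=\eps^{1/4}L^2\le\phi^{M+1}.
\]
Partition $\R^3$ into cubes $Q$ with centres $y_Q$. Let $(Y^Q,\Sigma^Q)$ solve \eqref{model} with the initial set $(\cP\cap B(y_Q,L^2))^\flat$ and the matrix $A_Q(t)=\nabla U(t,\Phi_t(\eps y_Q))$, and let $Z_Q$ be its average stress over $Q$. Lemma \ref{l:mean} at order $M+1$, with $\delta=C\eps L^2$, and Theorem \ref{th:law} give
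\[
\E Z_Q(t)=\TT(t,\Phi_t(\eps y_Q))+O(\phi^{M+1}).
\]
At most $C\eps^{-3}$ cubes can contain points. For $p$ and $k$ large we therefore have $\E\max_Q|Z_Q-\E Z_Q|^3\le CL^{-3/5}$. By Markov's inequality and \eqref{prob}, with probability tending to one $\cP$ is admissible and
\begin{equation}\label{event}
\Big\|\max_Q\big|Z_Q(t)-\TT(t,\Phi_t(\eps y_Q))\big|\Big\|_{L^3(0,T)}\le C\phi^{M+1}.
\end{equation}
The rest of the proof is deterministic. Fix a weak solution. Let $[0,t_1]$ be the largest subinterval of $[0,T]$ on which $(X_i/\eps)$ is $c_*$-regular, so that Lemma \ref{l:NS} applies. The field $x\mapsto\fint_{B(x,\eps)}u$ is solenoidal and, by \eqref{lip}, Lipschitz. Its flow $\Psi_t$ preserves volume, is uniformly bi-Lipschitz, and satisfies $X_i(t)=\Psi_t(X_i(0))$.

\medskip\noindent\emph{Step 3. Averaging in time.}
For $t<0$ extend $u$ and $\Sigma$ by zero and $X_i$ by $X_i(0)$. Put $\av f(t)=\fint_{t-\tau}^tf$ and
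\[
\bar U=\eta_\lambda*\av u,\qquad\hat Y_i=\av{X_i}/\eps,\qquad\hat\Sigma_i=\av{\Sigma_i}.
\]
By \eqref{lip}, $\nabla\bar U$ and the $\hat\Sigma_i$ are bounded, and $|\hat Y_i-X_i/\eps|\le C\eps^{1/2}$.

For $r\ge\eps$ we have $\|u-\eta_r*u\|_{(2)}\le Cr$. By \eqref{whole}, $\eta_r*u$ changes by at most $C\tau/r$ during a time $\tau$. Taking $r=\sqrt\tau$, we obtain for $0\le s\le t\le s+\tau$
\begin{equation}\label{time}
\|u(t)-u(s)\|_{(2)}\le C\eps^{3/4},\qquad\text{and so}\quad\|u(t)-\bar U(t)\|_{(2)}\le C\eps^{3/4}\quad\text{if }t\ge\tau .
\end{equation}

Now convolve \eqref{whole} with $G_\lambda$. This gives the exact identity
\[
u=\tilde u+G_\lambda*\DIV\Sigma,\qquad\tilde u=\eta_\lambda*u-G_\lambda*(\partial_tu+u\cdot\nabla u).
\]
Since $u$ is rigid on the balls, it follows that, with $Y_i=X_i/\eps$,
\begin{equation}\label{exact}
\sum_j\cG(Y_i-Y_j)\Sigma_j=-D\tilde u(X_i+\eps\,\cdot),\qquad Y_i'=\frac1\eps\fint_{B_i}\tilde u+\sum_j\cV(Y_i-Y_j)\Sigma_j .
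\end{equation}
The kernel $\nabla G_\lambda$ has $L^1$ norm $C\lambda$, and $\nabla^2G_\lambda$ is a truncated Calder\'on--Zygmund kernel. So \eqref{lip} gives $\|\nabla\tilde u\|_*\le CL$ and $\|\nabla^2\tilde u\|_*\le C\ell/\eps$. Since $\av{\partial_tu}=(u(t)-u(t-\tau))/\tau$, \eqref{time} gives for $t\ge\tau$
\[
\|\nabla(\av{\tilde u}-\bar U)\|_{(2)}\le C\lambda(\eps^{3/4}/\tau+1)\le C\iota .
\]
Average \eqref{exact} over $(t-\tau,t)$. Replacing $Y(s)$ by $\hat Y(t)$ costs $C\eps^{1/2}L$, by the bounds on $\tilde u$ and by \eqref{sum}. Therefore, for $t\ge\tau$:
\begin{equation}\label{red}
\begin{gathered}
(\hat Y,\hat\Sigma)\text{ satisfies \eqref{exact} with $\bar U$ in place of $\tilde u$,}\\
\text{with residuals bounded by }C\iota .
\end{gathered}
\end{equation}
For $t<\tau$ the residuals are bounded by $C$.

\medskip\noindent\emph{Step 4. Comparison of the stresses.}
Set $\mathsf e(t)=\|\bar U(t)-U(t)\|_{W^{1,\infty}}$ and $\mathsf E=\|\mathsf e\|_{L^3(0,t_1)}+\iota$. By \eqref{time} and Gr\"onwall's lemma, $\|\Psi_t-\Phi_t\|_\infty\le C\mathsf E$.

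Fix $Q$ and keep only the balls with $x_i\in B(y_Q,L^2)$. They lie within $C\mathsf E$ of $\Phi_t(\eps y_Q)$. So, by \eqref{red} and the last part of Lemma \ref{l:stab}, the residuals of $(\hat Y,\hat\Sigma)$ for the matrix $A_Q$ are bounded by $C$, and in $B(y_Q,L^2/4)$ by
\[
e(t)=C\big(\mathsf e(t)+\mathsf E+1_{\{t<\tau\}}\big),\qquad\|e\|_{L^3}\le C\mathsf E .
\]
The same is true for $(Y^Q,\Sigma^Q)$ restricted to these indices. From \eqref{local} we get, for $x_i,x_j\in B(y_Q,L^2/8)$,
\begin{equation}\label{comp}
|(\hat Y_i-\hat Y_j)-(Y_i^Q-Y_j^Q)|\le C\mathsf E\,x_{ij},\qquad\|\hat\Sigma_i-\Sigma_i^Q\|\le Ce(t).
\end{equation}

Let $F_1=\eta_\lambda*(\av\Sigma-\TT)$ and $\mathsf d(t)=\|F_1\|_\infty+\lambda\|\nabla F_1\|_\infty$. Apply \eqref{coarse}, in the variable $x/\eps$ and under the time average, with the map $\Psi_t$. A cube contains at most $C\phi\ell|Q|$ points, so \eqref{comp} allows us to replace $\hat\Sigma_i$ by $\Sigma_i^Q$ at a cost $C\phi\ell\,e(t)$. Next use \eqref{event} to replace $Z_Q$ by $\TT(t,\Phi_t(\eps y_Q))$. For $y\in Q$ this differs from $\TT(t,\Psi_t(\eps y))$ by at most $C\phi\mathsf E$. Since $\Psi_t$ preserves volume, what remains is the convolution of $\TT$. Hence
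\begin{equation}\label{d}
\|\mathsf d\|_{L^3(0,t_1)}\le C\big(\phi\ell\,\mathsf E+\phi^{M+1}\big).
\end{equation}

\noindent\emph{Step 5. Comparison of the velocities.}
The operator $\cK$ commutes with both averages, so
\[
\bar U-U=I+\cK F_1-\cK F_2,\qquad F_2=\eta_\lambda*\big(\av{u\otimes u}-U\otimes U\big),
\]
where $I=\eta_\lambda*\big(\av{e^{t\Delta}u_\eps^{in}}-e^{t\Delta}u_0(0)\big)+\eta_\lambda*U-U$. By \eqref{init} and \eqref{time}, for $t\ge\tau$,
\[
\|I\|_{W^{1,\infty}}\le C\iota,\qquad\|F_2\|_\infty+\lambda\|\nabla F_2\|_\infty\le C\big(\|\bar U-U\|_\infty+\iota\big).
\]
Both quantities are bounded for $t<\tau$. We use the kernel bounds
\begin{gather*}
\|e^{t\Delta}\mathbb P\DIV F\|_\infty\le Ct^{-1/2}\|F\|_\infty,\\
\|\nabla e^{t\Delta}\mathbb P\DIV F\|_\infty\le C\min\big(t^{-1}\|F\|_\infty,\ t^{-1/2}\|\nabla F\|_\infty\big).
\end{gather*}
The first one and Gr\"onwall's lemma give $\sup_{t\ge\tau}\|\bar U-U\|_\infty\le C(\|\mathsf d\|_{L^3}+\iota)$. The second one then gives $\mathsf E\le C\ell(\|\mathsf d\|_{L^3}+\iota)$. Since $\phi\ell^2\to0$, \eqref{d} implies
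\[
\mathsf E\le C\ell\phi^{M+1},\qquad\|\mathsf d\|_{L^3}\le C\phi^{M+1},\qquad\sup_{t\le t_1}\|u-U\|_{(2)}\le C\phi^{M+1}.
\]
In the last bound we used \eqref{time}, which also covers $t<\tau$. The estimates for $X_i'$ and $X_i$ follow from $X_i'=\fint_{B_i}u$.

\medskip\noindent\emph{Step 6. Continuation.}
Pairs with $x_{ij}\le L$ satisfy the conditions of $\frac32c_*$-regularity, by \eqref{comp} and because $Y^Q$ is $2c_*$-regular. For $x_{ij}>L$ and $t\ge\tau$, \eqref{red} together with \eqref{sum} and \eqref{V} below gives
\[
|\hat Y_i'-\hat Y_j'|\le\|\nabla\bar U\|_\infty|\hat Y_i-\hat Y_j|+C(1+\theta x_{ij})\le\big(a+\mathsf e(t)+o(1)\big)|\hat Y_i-\hat Y_j| .
\]
So the distance of such a pair changes by a factor of at most $e^{aT+1}$. Thus $(X_i/\eps)$ is $\frac32c_*$-regular on $[0,t_1]$, and $t_1=T$. \qed

\section{Proof of Lemmas \ref{l:exist}, \ref{l:stab} and \ref{l:mean}}\label{sec:model}

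For $|r|\ge2+c$ we have $\|\nabla^q\cG(r)\|\le C|r|^{-3-q}$ and $\|\nabla^q\cV(r)\|\le C|r|^{-2-q}$, and both operators vanish for $|r|>2L+2$. For a regular family it follows that
\begin{equation}\label{V}
\|\cG(Y_i-Y_m)\|\le C\kappa_{im},\qquad\|\cV(Y_i-Y_m)-\cV(Y_j-Y_m)\|\le Cx_{ij}(\kappa_{im}+\kappa_{jm}).
\end{equation}
For the second bound, use the mean value theorem if $x_{ij}$ is less than a small multiple of $x_{im}$. Otherwise $x_{im}+x_{jm}\le Cx_{ij}$, and the two terms can be bounded separately. The same argument applies to the derivatives with respect to $Y$, in directions of norm one for $\|Y\|=\sup|Y_i-Y_j|/x_{ij}$.

\begin{proof}[Proof of Lemma \ref{l:exist}]
For later use, multiply every term of \eqref{model} by which a cluster $\cC$ acts on a different cluster by a parameter $z_\cC\in[0,1]$. The system becomes
\begin{equation}\label{z}
(\mathsf G^0+\mathsf G^1)\Sigma=-A^{sym},\qquad Y'=AY+(\mathsf V^0+\mathsf V^1)\Sigma ,
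\end{equation}
where $\mathsf G^0,\mathsf V^0$ contain the interactions inside clusters, and $\mathsf G^1,\mathsf V^1$ are linear in $z$. We give $\Sigma$ the norm of $\ell^\infty(\cD)$, and $Y$, modulo translations, the norm above.

At a $c$-regular $Y$, the operators $\mathsf G^0,\mathsf V^0$ and their derivatives are bounded by $C$. By \eqref{V} and \eqref{sum}, $\mathsf G^1,\mathsf V^1$ and their derivatives are bounded by $C\theta\|z\|_\infty$. The only terms not covered by \eqref{V} are those with $m\sim j\not\sim i$, or the reverse, and they are at most $CR^{-2}\le CR^{-3}x_{ij}$.

For one cluster, let $v=G*\DIV\sum_i\Sigma_i(\cdot-Y_i)$. Testing its equation with $v$ and with the fields \eqref{ext} gives
\[
-\sum_i\int_B\Sigma_i:Dv(Y_i+\cdot)=\|\nabla v\|_{L^2}^2\ge C^{-1}\sum_i\|\Sigma_i\|^2 .
\]
Replacing $G$ by $G_L$ is a perturbation of size $O(L^{-2})$. Hence $\mathsf G^0$ has a bounded inverse, and so has $\mathsf G^0+\mathsf G^1$. Thus \eqref{z} is a smooth differential equation as long as $Y$ is $c$-regular, and
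\[
\|Y'-W\|\le C_c\theta ,
\]
where $W_i$ is the velocity of the sphere $i$ when its cluster is alone in the Stokes flow $Ax$.

By Lemma \ref{l:lub} in Appendix \ref{app:A}, $|W_i-W_j|\le C_ka|Y_i-Y_j|$, and the function $\Lambda$ of each cluster satisfies $\Lambda'\le C_ka(1+\Lambda)+C_c\theta$. Here $C_k$ does not depend on $c$. Once $\phi$ is small in terms of $c$, Gr\"onwall's lemma shows that $Y$ is $2c_*$-regular, with $c_*$ depending only on $a,T,b,k$. Choosing $c=c_*$ proves existence on $[0,T]$.

For $z\equiv1$, let $\Psi_t$ be the flow of $x\mapsto Ax+\sum_j\fint_{B(x,1)}v_{\Sigma_j}(\cdot-Y_j)$. This field is solenoidal, it equals $Y_i'$ at $Y_i$, and it is Lipschitz by the counting in \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:stab}]
The last assertion is \eqref{V}. Let
\[
\delta_1=\sup_{i\ne j}\frac{|\delta Y_i-\delta Y_j|}{x_{ij}(\omega_i+\omega_j)},\qquad\delta_2=\sup_i\frac{\|\delta\Sigma_i\|}{\omega_i}.
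\]
Both families are regular, so their values of $Y_i-Y_m$ can be joined by a path of length $C|\delta Y_i-\delta Y_m|$ on which $|r|\ge2+c$ and $|r|$ is comparable to $x_{im}$. Hence $\cG(Y_i-Y_m)$ changes by at most $C\kappa_{im}(\omega_i+\omega_m)\delta_1$. By \eqref{weight}, $\mathsf G^0+\mathsf G^1$ has a bounded inverse in the weighted norm. So $\delta_2\le C(\delta_1+r)$.

In the two cases used for \eqref{V}, the same reasoning shows that the term $[\cV(Y_i-Y_m)-\cV(Y_j-Y_m)]\Sigma_m$ changes by at most
\[
Cx_{ij}(\kappa_{im}+\kappa_{jm})(\omega_i+\omega_j+\omega_m)(\delta_1+\delta_2).
\]
In the first case one writes the bracket as an integral of $\nabla\cV\,(Y_i-Y_j)$. By \eqref{weight}, the terms containing $\omega_m$ sum to at most $Cx_{ij}(\omega_i+\omega_j)(\delta_1+\delta_2)$, and so do the others. Therefore $\delta_1(t)\le C\int_0^t(\delta_1+\delta_2+r)$, and Gr\"onwall's lemma concludes.
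\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mean}]
\emph{Step 1. Concentration.}
Divide space into cells of side $d$, and let $Z_Q^c$ be the value of $Z_Q$ after resampling the cell with centre $c$. The Burkholder inequality gives
\[
\|Z_Q-\E Z_Q\|_{L^p}^2\le C_p\sum_c\|Z_Q-Z_Q^c\|_{L^p}^2 .
\]
Since $Z_Q$ is bounded, \eqref{prob} allows us to assume that both sets are admissible. The thinned sets differ by at most $C\ell$ points, all within $Cd$ of $c$. After discarding these points, both solutions have residuals bounded by $C\omega_i$, where $\omega_i=(1+|x_i-c|/d)^{-2}$.

This weight satisfies \eqref{weight}. Indeed $\omega_j\le C\omega_i$ when $x_{ij}\le\frac12(d+|x_i-c|)$, and the remaining $j$ contribute at most $C\phi\ell\omega_i$. So Lemma \ref{l:stab} gives $\|\delta\Sigma_i\|\le C\omega_i$, and
\[
|Z_Q-Z_Q^c|\le C\ell d^{-1}\big(\sqrt L+\operatorname{dist}(c,Q)\big)^{-2}.
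\]
The sum of the squares over all cells is at most $C\ell^2d^{-5}L^{-1/2}\le CL^{-1/2}$.

\medskip\noindent\emph{Step 2. Reduction to a tagged sphere.}
The process can be coupled to one of constant intensity $s/|B|$ so that the two differ with probability at most $C\delta L^6$. We may thus assume that $s(x)=s$. By the Mecke formula \cite{LP}, $\E Z_Q$ is the average over $x_0\in Q$ of $s\,g(s)$, where
\[
g(s)=\E\big[F(S)1_{\{S\cup\{x_0\}\text{ admissible}\}}\big]
\]
and $F$ now refers to the sphere which starts at $x_0$. We claim that for all $K$ and $M$, if $k$ is large, there is a polynomial $\sum_{m\le m_1}c_ms^m$, with $m_1\ge M$ independent of $\phi$, such that
\begin{equation}\label{poly}
\begin{gathered}
\sup_{s\le\phi}\Big|g(s)-\sum_mc_ms^m\Big|\le CL^{-K},\qquad|c_m|\le C\phi^{-m},\\
|c_m-\cT^L_{m+1}|\le CL^{-K}\quad\text{for }m\le M .
\end{gathered}
\end{equation}

\noindent\emph{Step 3. Proof of \eqref{poly}.}
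The variational equations of \eqref{z} show that the $j$-th derivative of its solution with respect to $z\in\ell^\infty$ has norm at most $C\theta^j$. Let $P(S)$ be the Taylor polynomial of degree $n$ of $F(S)$ at $z=0$, evaluated at $z\equiv1$. On admissible sets,
\[
|F-P|\le C\theta^{n+1}.
\]
Choose $n$ so large that $L^{3M}\theta^{n+1}\le L^{-K}$.

To compute $\partial_{z_{\cC_1}}\cdots\partial_{z_{\cC_j}}F$ at $z=0$ we may set all other parameters to zero. The clusters $\cC_1,\dots,\cC_j$ and the cluster of $x_0$ then form a closed system. So this derivative is a bounded function of these clusters alone. It vanishes unless they all lie within $CL$ of $x_0$. Therefore
\[
P(S)=\sum_{y\subset S}f(y)\,1_{\{\text{no point of }S\setminus y\text{ is within }R\text{ of }y\cup\{x_0\}\}},
\]
where $f$ is bounded, and vanishes unless $y\subset B(x_0,CL)$ and $y\cup\{x_0\}$ consists of at most $n+1$ clusters with at most $k$ points each. This formula defines $P$ for every finite $S$, with $|P(S)|\le C(1+\#S)^n$. For $k$ large, \eqref{prob} and the Cauchy--Schwarz inequality give $|g(s)-\E P|\le CL^{-K}$.

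By the Mecke formula,
\[
\E P=\sum_{j\le k(n+1)}\frac{s^j}{j!\,|B|^j}\int f(y_1,\dots,y_j)\,e^{-s\,\nu(y)}\,dy,\qquad0\le\nu(y)\le CR^3 .
\]
Since $sR^3\le\phi^{1/2}$, this function of $s$ differs on $[0,\phi]$ by $O(L^{-K})$ from its Taylor polynomial $\sum c_ms^m$ of a sufficiently high fixed degree. That polynomial is bounded on $[0,\phi]$, because $g$ is. Hence $|c_m|\le C\phi^{-m}$.

On the other hand, we can expand in powers of $s$ the formula
\[
\E P=e^{-sL^6}\sum_j\frac{s^j}{j!\,|B|^j}\int_{B(0,L^2)^j}P .
\]
This shows that $c_m$ is given by \eqref{Tm} with $P$ in place of $F$. For $m\le M<k$ all the sets in that formula are admissible, and both integrands are supported in $B(x_0,CL)^m$. So $|c_m-\cT^L_{m+1}|\le CL^{3m}\theta^{n+1}$, which proves \eqref{poly}.

\medskip\noindent\emph{Step 4. Conclusion.}
Apply \eqref{poly} with the same $L$ but with $\phi'=\phi^{1/(2M)}$ in place of $\phi$. The change in the notion of admissibility alters $g(s)$, for $s\le\phi$, by $O(L^{-K})$, by \eqref{prob}. For $s\le\phi$ the terms with $m\ge M$ are bounded by $C(\phi/\phi')^M=C\phi^{M-1/2}$. Multiplying by $s$ gives the expansion of $\E Z_Q$.

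Finally, the right-hand side of \eqref{z} is smooth in $A$. So Step 3 applies equally to any directional derivative of $F$ with respect to $A$. It bounds the corresponding derivative of $\cT^L_{m+1}$ by $C\phi^{-m}=CL^{m/\beta}$, and $\beta$ is arbitrary.
\end{proof}

\section{Proof of Lemma \ref{l:NS}}\label{sec:NS}

By Lemma \ref{l:strong} in Appendix \ref{app:B}, $u$ is a strong solution for a short time and remains so as long as $\int\|u\|_{L^5}^5\,dt$ is finite. Note that $\|u\|_{L^5}^5\le C_\eps\|u\|_{(5)}^3\|u\|_{H^1}^2$. By continuity, it is enough to work on an interval on which $u$ is strong and
\begin{equation}\label{boot}
\sup_t\|u-u_0\|_{(5)}\le\phi^{1/2},\qquad\|u\cdot\nabla u\|_*\le\eps^{-1/2},
\end{equation}
and to prove there \eqref{lip} and a strict improvement of \eqref{boot}. In particular we may use $|X_i'|\le C$.

\medskip\noindent\emph{Step 1. Decomposition.}
The functional $\psi\mapsto\int(\partial_tu+u\cdot\nabla u)\cdot\psi+\nabla u:\nabla\psi$ vanishes on solenoidal fields which are rigid on the balls. By \eqref{ext} and the Riesz theorem it equals $-\int\Sigma:D\psi$, with $\Sigma_i\in L^2_t(\cD)$. This is \eqref{whole}. Put $K=1+\|\Sigma\|_*$, which is finite.

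Let $v_j^{in}$ be the part of $u_\eps^{in}-u_0(0)$ supported near the ball $j$. It is solenoidal, hence of mean zero, and it is bounded by $C\eps$. Let $v_j$ be the sum of $e^{t\Delta}v_j^{in}$ and of $\cK$ applied to the stress of the ball $j$. With $v_\cC=\sum_{j\in\cC}v_j$ we have
\[
u=u_0+w+\sum_\cC v_\cC,\qquad w=-\cK H,\qquad H=u\otimes u-u_0\otimes u_0 .
\]

\noindent\emph{Step 2. The field acting on a cluster.}
Let $r=|x-X_j(t)|\ge C\eps$. Since the speeds are bounded, $|x-y|+\sqrt{t-s}\ge C^{-1}(r+\sqrt{t-s})$ for $y\in B_j(s)$. We use the bounds on $\Gamma$, summed over time intervals of length $\eps^2$, and the bound $C|x|^{-4}$ for the kernel of $\mathbb P\DIV$. They give
\begin{equation}\label{far}
|\nabla^qv_j|\le CK\eps^3r^{-2-q},\qquad|\partial_tv_j|\le C\big(K+\|\Sigma_j(t)\|\big)\eps^3r^{-4}.
\end{equation}

To estimate $w$ on a parabolic cylinder of size $\eps$, split $H$ with a smooth cut-off at the same scale. We apply $L^2$ maximal regularity to the inner part and the kernel bounds to the outer part. By \eqref{boot},
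\begin{equation}\label{w}
\|\nabla w\|_*+\eps\|\nabla^2w\|_*+\eps\|\partial_tw\|_*\le C\ell\|H\|_*+C\eps\|\DIV H\|_*\le C\theta .
\end{equation}
The trace inequality then gives $\sup_t\|\nabla w\|_{(2)}\le C\theta$.

Different clusters stay $c_*R\eps$ apart, and regularity carries the counting in \eqref{sum} over to all times. So \eqref{far} and \eqref{w} show that $g=u-v_\cC$ satisfies, on cylinders of size $\eps$ within distance $c_*R\eps/4$ of the cluster $\cC$,
\begin{equation}\label{amb}
\|\nabla g\|_*+\eps\|\nabla^2g\|_*+\eps\|\partial_tg\|_*\le C(1+\theta K).
\end{equation}
Away from all clusters the same holds for $u$ itself.

\medskip\noindent\emph{Step 3. The response of one cluster.}
We divide lengths and velocities by $\eps$ and time by $\eps^2$. The balls now have radius one and speed at most $C\eps$. We use a restriction operator as in \cite{BN}, where it is credited to Feireisl, Roy and Zarnescu. Let $\chi_i$ be a cut-off of the $i$-th ball supported in its $c_*/2$-neighbourhood. Let $\mathcal B_i$ be a Bogovski\u{\i} operator on the surrounding annulus, translated with the ball. Put
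\[
\tilde g=\sum_{i\in\cC}\Big(\chi_i(g-\bar g_i)-\mathcal B_i\big[\nabla\chi_i\cdot(g-\bar g_i)\big]\Big),\qquad\bar g_i=\fint_{B_i}g .
\]
Then $z=v_\cC+\tilde g$ is solenoidal and rigid on the balls of $\cC$. It has $\partial_tz\in L^2_{t,x}$: near $\cC$ this follows from $v_\cC=u-g$, and elsewhere from \eqref{far}. It solves the linear problem \eqref{lin} for these balls with $q=\partial_t\tilde g-\Delta\tilde g$.

The support of $q$ has bounded measure, so $|\int q\cdot z|\le C\|q\|_{L^2}\|\nabla z\|_{L^2}$. Therefore \eqref{energy} gives, for $\mathcal E=\|z\|_{H^1}^2$,
\begin{equation}\label{E}
\mathcal E'+\|\nabla z\|_{L^2}^2+\|\partial_tz\|_{L^2}^2\le C\|q\|_{L^2}^2,\qquad\mathcal E(0)\le C .
\end{equation}

For $n\ge1$ let $N(f)=\sup_t(\fint_{t-n}^t\|f\|_{L^2}^2)^{1/2}$. Put $Z=N(\nabla z)+N(\partial_tz)$ and $K_1=1+\theta K$. The next constants do not depend on $n$. By \eqref{amb}, the quantities $N(q)$, $N(\tilde g)$, $N(\nabla\tilde g)$ and $N(\partial_t\tilde g)$ are at most $CK_1$. Testing the equation of $v_\cC$ with the fields \eqref{ext} gives $N(\Sigma_\cC)\le C(Z+K_1)$, where $\Sigma_\cC$ is the stress of the cluster. Moreover
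\[
\|e^{t\Delta}\mathbb P\DIV\Sigma_\cC\|_{L^2}\le Ct^{-1/2}(1+t)^{-3/4}\|\Sigma_\cC\|_{L^2},
\]
and this function of $t$ is integrable on $(0,\infty)$. Hence $N(z)\le C(Z+K_1)$.

Now integrate \eqref{E} up to time $t$. We start from $0$ if $t\le2n$, and otherwise from a time in $(t-2n,t-n)$ at which $\mathcal E\le N(z)^2+Z^2$. We find
\[
Z^2\le\frac Cn(Z+K_1)^2+CK_1^2 .
\]
For $n$ large and fixed, this gives $Z\le CK_1$ and then $\sup\mathcal E\le CK_1^2$. Taking the maximum over all clusters, we obtain $K\le C(1+\theta K)$. Hence $K\le C$.

\medskip\noindent\emph{Step 4. Closing the estimates.}
We return to the original variables. Steps 2 and 3 give $\sup_t\|\nabla u\|_{(2)}+\eps\|\partial_tu\|_*\le C$ and $\sup_t\|v_\cC\|_{(5)}\le C\eps$. Summing \eqref{far} with $q=0$ over the other clusters gives $\|\sum_\cC v_\cC\|_{(5)}\le C\phi\ell$. By Young's inequality,
\[
\|e^{t\Delta}\mathbb P\DIV H\|_{(5)}\le Ct^{-4/5}\|H\|_{(5/2)}\le Ct^{-4/5}\|u-u_0\|_{(5)} .
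\]
Gr\"onwall's lemma now yields $\|u-u_0\|_{(5)}\le C\phi\ell$, which improves the first bound in \eqref{boot}.

The gaps are at least $c_*\eps$, so the local interior and boundary $H^2$ estimates for the steady Stokes system \cite[Chapter IV]{Ga} give
\begin{equation}\label{ell}
\Big(\fint_{B(x,\eps)}|\nabla u|^6\Big)^{1/3}\le C\fint_{B(x,2\eps)}|\nabla u|^2+\eps^2|\partial_tu+u\cdot\nabla u|^2 .
\end{equation}
The average of the right-hand side over a time $\eps^2$ is bounded. H\"older's inequality then gives $\|u\cdot\nabla u\|_*\le C$. This improves the second bound in \eqref{boot} and completes the proof of \eqref{lip}. \qed

\appendix

\section{A lubrication estimate}\label{app:A}

Consider at most $k$ unit balls with centres $Y_i$ and gaps $h_{ij}=|Y_i-Y_j|-2>0$. Let $v\in\dot H^1$ minimise $\|\nabla v\|_{L^2}$ among the solenoidal fields for which $\mathsf u=Ax+v$ is rigid on each ball. This is the Stokes flow described by \eqref{model} with $G$ in place of $G_L$. Let $W_i=\fint_{B(Y_i,1)}\mathsf u$.

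\begin{Lemma}\label{l:lub}
We have $|W_i-AY_i|\le C_k|A|$. There is a nonincreasing, locally Lipschitz function $\Lambda_0$ on $(0,\infty)$, which vanishes for $h\ge1$ and tends to infinity at $0$, such that $\Lambda=\sum_{i<j}\Lambda_0(h_{ij})$ satisfies
\[
|\nabla\Lambda\cdot W|\le C_k|A|(1+\Lambda).
\]
The constant $C_k$ does not depend on the gaps.
\end{Lemma}

\begin{proof}
We can cover the balls by balls $B(y_j,r)$ with $r\le5^k$ whose doubles are disjoint: whenever two doubles meet, discard one ball and multiply $r$ by five. Cutting off a vector potential of $-A(x-y_j)$ in each double gives a competitor for $v$. So $\|\nabla v\|_{L^2}\le C_k|A|$, and the first claim follows from the Sobolev inequality.

For the second claim we test with a field which dilates each group of almost touching balls. Fix small absolute constants $r_0$ and $h_1$, and call $(i,j)$ a contact if $h_{ij}<h_1$. Choose vectors $\xi_i$ with $|\xi_i|\le3k$ and $\xi_i-\xi_j=Y_i-Y_j$ for all contacts.

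For a pair $i\ne j$ use coordinates $(x',x_3)$ centred at the midpoint $y_{ij}$, with third axis along $Y_i-Y_j$. Put $g=\frac12\min(h_{ij},h_1)+\gamma(|x'|)$. Here $\gamma$ is smooth and nondecreasing, equal to $1-\sqrt{1-r^2}$ for $r\le r_0$, not larger than this for $r\le1$, and constant for $r\ge2r_0$. Let $P(s)=(3s-s^3)/2$ on $[-1,1]$, extended by $\pm1$, and set
\[
\chi_{ij}=\tfrac12\big(1+P(x_3/g)\big),\qquad\chi_i=\chi(\cdot-Y_i)\prod_{j\ne i}\chi_{ij},
\]
where $\chi\in C_c^\infty(B(0,3))$ equals one on $B(0,2)$. Then $\chi_i$ is one on the ball $i$ and zero on the other balls.

For a contact, let $\mathcal N_{ij}=\{|x'|<r_0,\ |x_3|<g\}$. Every other centre is at distance more than $1.7$ from $y_{ij}$. So these regions are uniformly separated, and in $\mathcal N_{ij}$ we have $\chi_i=\chi_{ij}$, $\chi_j=1-\chi_{ij}$ and $\chi_m=0$ for $m\ne i,j$. By adding gradients to $\frac12\xi_i\times(x-Y_i)$, we find potentials $\mathcal A_i$, bounded in $C^2(B(Y_i,3))$, with $\curl\mathcal A_i=\xi_i$ and $\mathcal A_i=\frac12\xi_i\times(x-y_{ij})$ in each $\mathcal N_{ij}$.

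The field $\varphi=\curl\sum_i\chi_i\mathcal A_i$ equals $\xi_i$ on the ball $i$, so $\int\nabla\mathsf u:\nabla\varphi=0$. Outside the regions $\mathcal N_{ij}$ we have $|\nabla\varphi|\le C_k$. In $\mathcal N_{ij}$, with $h=h_{ij}$,
\[
\varphi=\frac{\xi_i+\xi_j}2+\Big(1+\frac h2\Big)\curl\Big(\frac12P(x_3/g)\,e_3\times x\Big).
\]
Its horizontal part satisfies $\partial_3\varphi'=(1+\frac h2)\frac32x'x_3g^{-3}$. All other first derivatives are $O(1/g)$, and $\int_{\mathcal N_{ij}}g^{-2}\le C|\log h|$.

Let $\dot h=(W_i-W_j)\cdot e_3$. The radial component of a rigid field has mean zero on every horizontal circle centred on the axis. By incompressibility, the outward flux of $\mathsf u$ through $\{|x'|=r,\ |x_3|<g\}$ is $-\pi r^2\dot h$. Integrating by parts in $x_3$, we obtain the exact identity
\[
\int_{\mathcal N_{ij}}\frac{3x_3}{2g^3}\,x'\cdot\partial_3\mathsf u'=c(h)\,\dot h,\qquad c(h)=\frac{3\pi}2\int_0^{r_0}\frac{r^3}{g^3}\,dr\ge\frac1{Ch}.
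\]
Therefore
\[
\Big|\sum_{\text{contacts}}\Big(1+\frac{h_{ij}}2\Big)c(h_{ij})\,\dot h_{ij}\Big|\le C_k|A|\Big(1+\sum_{\text{contacts}}|\log h_{ij}|\Big)^{1/2}.
\]
It remains to take $\Lambda_0(h)=\int_h^{h_1}(1+s/2)c(s)\,ds$ for $h<h_1$, and $\Lambda_0(h)=0$ otherwise.
\end{proof}

\section{Strong solutions in a given geometry}\label{app:B}

Consider finitely many unit balls moving with speeds at most $\mu$, with gaps bounded below. Let $V(t)$ be the space of solenoidal $H^1$ fields which are rigid on the balls. Constants depend on the number of balls and on the bound for the gaps.

\begin{Lemma}\label{l:strong}
(i) For $q\in L^2_{t,x}$ and $z(0)\in V(0)$, there is a unique $z\in L^\infty_tH^1\cap H^1_tL^2$ with $z(t)\in V(t)$ and
\begin{equation}\label{lin}
\int\partial_tz\cdot\psi+\nabla z:\nabla\psi=\int q\cdot\psi\qquad\text{for all }\psi\in V(t).
\end{equation}
With $L^2$ norms, and in integrated form between any two times,
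\begin{equation}\label{energy}
\begin{aligned}
\tfrac d{dt}\|z\|^2+2\|\nabla z\|^2&=2\textstyle\int q\cdot z,\\
\tfrac d{dt}\|\nabla z\|^2+\|\partial_tz\|^2&\le C\|q\|^2+C(\mu+\mu^2)\|\nabla z\|^2 .
\end{aligned}
\end{equation}
(ii) Consider a weak solution of \eqref{fluid}--\eqref{body} with initial velocity in $H^1$, on a time interval without contact. It belongs to the class in (i) for a short time, and it stays in this class as long as $\int\|u\|_{L^5}^5\,dt$ is finite.
\end{Lemma}

\begin{proof}
(i) By cutting off vector potentials, construct a solenoidal field $\mathsf b$ which is supported near the balls, equals the velocity of the centre in a neighbourhood of each ball, and has spatial derivatives of size $C\mu$. The Piola transform by its flow maps $V(0)$ onto $V(t)$. It turns \eqref{lin} into an equation on $V(0)$ whose principal forms are symmetric and Lipschitz in time, and which we solve by the Galerkin method.

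The time derivative in the fixed geometry corresponds to the test function $\partial_tz+[\mathsf b,z]$, where $[\mathsf b,z]=\mathsf b\cdot\nabla z-z\cdot\nabla\mathsf b$. The Sobolev inequality and an integration by parts give
\[
\|[\mathsf b,z]\|\le C\mu\|\nabla z\|,\qquad\Big|\int\nabla z:\nabla[\mathsf b,z]\Big|\le C\mu\|\nabla z\|^2 .
\]
This yields the second line of \eqref{energy}. The first line follows by testing with $z$, and it implies uniqueness. We may therefore restart the construction at any time.

(ii) The weak solution provides Lipschitz trajectories, which we regard as given. The Stokes estimate behind \eqref{ell} gives $\|\nabla z\|_{L^6}\le C(\|\nabla z\|+\|q-\partial_tz\|)$. Together with (i), a contraction argument gives a maximal solution $z$ of \eqref{lin} with $q=-z\cdot\nabla z$ and $z(0)=u(0)$. Its time of existence is bounded below in terms of $\|z(0)\|_{H^1}$. Since
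\[
\|z\cdot\nabla z\|\le\|z\|_{L^5}\|\nabla z\|^{2/5}\|\nabla z\|_{L^6}^{3/5},
\]
\eqref{energy} shows that $z$ can be continued while $\int\|z\|_{L^5}^5\,dt$ is finite.

The fields $u(t)$ and $z(t)$ lie in the same space $V(t)$. So $u$ is a test function for $z$. Also $z$ is a test function for $u$, after approximating it in the fixed geometry by smooth fields which are rigid near the balls. Combining the two equations with the energy inequality gives
\[
\|(u-z)(t)\|^2\le C\int_0^t\|\nabla z\|^4\|u-z\|^2 .
\]
Hence $u=z$.
\end{proof}

\end{document}
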